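\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\Rev}{\mathsf{Rev}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calF}{{\cal F}}
\newcommand{\calM}{{\cal M}}

\begin{document}

\title{\bf Nearly Optimal Dominant-Strategy Multi-Item Auctions\\ Are Neither Tractable nor Simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, unless $\mathrm{P}=\mathrm{NP}$, revenue maximization over randomized dominant-strategy auctions has no Polynomial Time Approximation Scheme (PTAS), even when the bidders are additive and all values are independent. Every value in the hard instances is drawn from one of six fixed distributions, each supported on at most three positive numbers. Constant factor approximations are known in this model, and the earlier hardness results for it concern only exact or almost exact optimization.

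The obstacle is not only the time needed to find the auction. Assuming a pseudorandom generator with constant locality and linear stretch, we construct instances on which no nearly optimal dominant-strategy auction can be run by a polynomial-size circuit. Both results also hold for approximately truthful auctions.
\end{abstract}

\section{Introduction}

A seller has $n$ items and faces $m$ additive bidders, and all $mn$ values are drawn independently from known distributions. This is the basic model of multi-item revenue maximization. For one item, Myerson's auction \cite{Myerson} is optimal, easy to compute, and truthful in dominant strategies. For many items, exact optimization is $\#\mathrm{P}$-hard \cite{DDT}, while simple dominant-strategy auctions earn a constant fraction of the optimum \cite{BILW,Yao15,CDeW}. The question left between these results is whether one can efficiently earn a $1-\eps$ fraction for every fixed $\eps>0$.

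Cai and Huang \cite{CH} gave strong evidence that one can. They consider values that have monotone hazard rates or, in their discrete model, lie in ranges of bounded ratio. They obtain a PTAS when the number of bidders is constant, and another when the bidders are identically distributed. Both cover dominant-strategy truthfulness, and both produce simple auctions. Their theorems leave out the case of many bidders with different distributions. Kothari et al.~\cite[Open Question 2]{KMSSW} later asked whether there is even a subexponential-time approximation scheme for multiple bidders with independent items.

We show that for dominant strategies the answer is no.

\subsection{Main Results}

As in \cite{CH}, we call a randomized mechanism {\em incentive compatible} (IC) if truthful bidding maximizes each bidder's expected utility whatever the others bid. Let $\opt$ be the largest expected revenue of an IC and individually rational (IR) mechanism.

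\begin{theorem}\label{thm:hard}
There is a constant $\eps>0$ such that it is NP-hard to approximate $\opt$ within a factor $1-\eps$ for additive bidders with independent values. This holds even if every value is drawn from one of six fixed distributions, each supported on at most three positive numbers.
\end{theorem}

These instances belong to the discrete bounded-ratio model of \cite{CH}. So the two approximation schemes for IC mechanisms in that model have no common generalization, unless $\mathrm{P}=\mathrm{NP}$. Under the Exponential Time Hypothesis, subexponential time does not help either (Corollary \ref{cor:algo}).

Theorem \ref{thm:hard} leaves open the possibility that simple and nearly optimal auctions exist but are hard to find. Any reasonable notion of simplicity implies that the auction can be run by a small circuit. Our second theorem rules this out, no matter how much time is spent designing the circuit.

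\begin{theorem}\label{thm:simple}
Suppose there is a pseudorandom generator with constant locality and linear stretch that is secure against polynomial-size circuits. Then there are a constant $\eps>0$ and a family of instances, with additive bidders and independent values drawn from seven fixed distributions, on which no IC and IR mechanism with revenue at least $(1-\eps)\opt$ has polynomial-size circuits.
\end{theorem}

On the same instances, an explicit polynomial-size {\em Bayesian} incentive compatible (BIC) mechanism does earn $(1-\eps)\opt$. So it is the dominant-strategy requirement that forces the complexity.

The constant $\eps$ in both theorems is tiny, and we have not tried to optimize it. We prove no hardness for approximating the BIC optimum. Our distributions are discrete, so the case of continuous monotone hazard rate distributions is not covered either.

\subsection{Overview of Techniques}

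Optimizing over randomized mechanisms is a linear program, though an exponentially large one. So it has no integrality constraint with which to encode an assignment. Moreover, a constant gap in revenue has to show up at typical profiles, and a typical profile is just a list of independent coin flips. Our solution is to encode a satisfying assignment in a {\em pairing} of the types of one bidder. The pairing certifies that every truthful auction loses revenue.

\paragraph{The Hub}
One bidder, the {\em hub}, has values $\one+s$ for $N$ items, where $s$ is uniform in $\{0,1\}^N$. Suppose the seller would like to give her the allocation $x(s)=x(0)+\delta Ms$, where $M$ is a sparse symmetric matrix. This rule can be implemented if $d^\top Md\ge0$ for all $d\in\{-1,0,1\}^N$. In that case an entry fee extracts nearly all of her welfare. On the other hand, suppose her types can be paired so that the differences $d$ of the pairs have $d^\top Md=-\Omega(N)$ on average. Then every truthful rule is far from the desired one on average. Our first step shows that it is NP-hard to tell these two cases apart. The main difficulty is that the pairing must preserve the uniform distribution exactly.

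\paragraph{The Wires}
The second step makes the seller want this allocation. We add $O(N)$ small bidders, called {\em wires}, each interested in an {\em input} item and an {\em output} item. Since the hub's welfare can be extracted, her value for an item acts as the seller's cost of giving it to a wire. A wire rarely wants its input. Still, when the input is cheap it pays to offer the wire a bundle discount, and that menu sells a $\delta$ fraction of the output to the wire's typical type. In this way the hub's value for one item controls how much of another item is left for her. The wires add up to the matrix $M$. The revenue at stake is of order $\delta N$, while collisions between wires cost only $O(\delta^2N)$.

\paragraph{Small Circuits}
For Theorem \ref{thm:simple} we let $M$ depend on a random string $\theta$ formed by the values of some other bidders. The desired allocation is implementable for almost all $\theta$, but not for typical outputs of the generator. A nearly optimal auction must approximate this allocation in the first case. An IC auction cannot approximate it in the second, because it has to be truthful however unlikely the other bids are. So running the auction breaks the generator.

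\subsection{Related Work}

Optimal BIC auctions for additive bidders can be computed in time polynomial in the number of types \cite{CDW12}, which is exponential in $n$ for independent items. Approximation schemes with a better dependence on $n$ are known under symmetry \cite{DW}, in the settings of \cite{CH}, and in quasi-polynomial time for one unit-demand buyer \cite{KMSSW}. For general independent additive values, Yao \cite{Yao15} gave a constant factor approximation in dominant strategies, and Cai, Devanur and Weinberg \cite{CDeW} improved the factor to $8$. Yao \cite{Yao17} also showed that the IC optimum can be strictly below the BIC optimum.

The closest lower bounds are those of Daskalakis, Deckelbaum and Tzamos \cite{DDT} and of Liu, Liu and Wang \cite{LLW}. The first proves $\#\mathrm{P}$-hardness for one additive bidder. The second proves it for i.i.d.~values, including dominant-strategy auctions with two items and many bidders. Neither excludes a PTAS. The known constant or larger inapproximability results use correlated values and deterministic mechanisms \cite{Briest,PP}, or combinatorial valuations \cite{CDW13,CW}. For one additive bidder, exponentially large menus are needed when $\eps$ is of order $1/n$ \cite{BGN}, but a large menu can have a small circuit. To our knowledge, our theorems are the first superpolynomial lower bounds on time or circuit size at a constant $\eps$ for randomized auctions with independent additive values.

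We use several known ideas. The link between truthfulness and convexity is due to Rochet \cite{Rochet}. Extracting concentrated welfare with a fixed charge appears in \cite{Armstrong,CH,Yao15}. Our bound for a single wire is a duality argument in the style of \cite{DDT,CDeW}. The wire has a rare and very high value that makes the largest allocation in a menu costly; this device also appears in \cite{LLW}. The use of expanders to enforce equalities comes from \cite{PY}. Applebaum, Ishai and Kushilevitz \cite{AIK} showed that local generators yield hard gap instances of constraint satisfaction.

\section{Preliminaries}\label{sec:prelim}

\subsection{Model}

Bidder $i\in[m]$ has value $v_{ij}\sim\calF_{ij}$ for item $j\in[n]$. The values are independent, and each $\calF_{ij}$ has a finite support that is given explicitly. A mechanism maps a profile of bids $v$ to allocation probabilities $x_{ij}(v)\ge0$, with $\sum_ix_{ij}(v)\le1$ for every $j$, and to expected payments $p_i(v)$. We often speak of a probability as a fraction of the item. The revenue is $\Rev=\E[\sum_ip_i(v)]$. Bids range over the supports.\footnote{Allowing all bids does not change $\opt$. To extend an IC and IR mechanism, give nothing to any bidder who has an opponent bidding outside the support. If just one bidder bids outside the support, give her her favorite among the empty outcome and the outcomes she could have obtained with a bid in the support.}

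A family of mechanisms is {\em succinct} if randomized circuits of size $\mathrm{poly}(m+n)$ map the bids to a realized allocation and to payments of absolute value at most $\mathrm{poly}(m+n)$. This is the meaning of ``has polynomial-size circuits'' in Theorem \ref{thm:simple}.

\subsection{Solution Concepts}

The utility of bidder $i$ at profile $v$ is $u_i(v)=v_i\cdot x_i(v)-p_i(v)$, and her {\em regret} is
$$r_i(v)=\max_{b_i}\{v_i\cdot x_i(b_i,v_{-i})-p_i(b_i,v_{-i})\}-u_i(v)\enspace.$$
We write $\Reg=\E[\sum_ir_i(v)]$.

\begin{definition}
A mechanism is {\em IR} if $u_i(v)\ge0$ for all $i$ and $v$. It is {\em $\eps$-IC} if $r_i(v)\le\eps$ for all $i$ and $v$, and {\em IC} if it is $0$-IC. It is {\em BIC} if no type of any bidder gains from a misreport in expectation over the values of the others.
\end{definition}

A mechanism is IC and IR if each bidder receives a favorite option from a menu that depends only on the other bids and contains the option of getting and paying nothing. All our menus contain this option, and we do not list it.

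\subsection{Tools from Complexity Theory}

\begin{theorem}[PCP Theorem \cite{AS,ALMSS}, with the size bound of \cite{Dinur}]\label{thm:pcp}
There are a constant $\gamma>0$ and a polynomial-time map from 3CNF formulas of size $k$ to 3CNF formulas of size $k\cdot\mathrm{polylog}(k)$ with the following property. Satisfiable formulas go to satisfiable formulas. Unsatisfiable formulas go to formulas in which every assignment violates at least a $\gamma$ fraction of the clauses.
\end{theorem}

By an {\em expander} on a set $V$ we mean a loopless multigraph of degree at most an absolute constant in which at least $\min\{|Y|,|V\setminus Y|\}$ edges leave every $Y\subseteq V$. Expanders of every size can be built in polynomial time (see \cite{Dinur}; repeat the edges to raise the expansion to $1$).

\begin{definition}\label{def:prg}
A {\em local generator} is a family of maps $G:\{0,1\}^\ell\to\{0,1\}^{2\ell}$ in which every output bit depends on $O(1)$ input bits, and whose output on a uniform input cannot be distinguished from uniform with non-negligible advantage by polynomial-size circuits.
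\end{definition}

Any linear stretch can be raised to $2\ell$ by a constant number of compositions. Such generators are constructed in \cite{AIK} from an assumption on decoding sparsely generated linear codes. We use them only in Section \ref{sec:simple}.

\section{Hardness of Nearly Optimal Mechanisms for Many Bidders}\label{sec:hard}

\begin{theorem}[Thm.~\ref{thm:hard} elaborated]\label{thm:hard2}
There are a constant $\eps>0$ and six distributions, each supported on at most three positive rationals, for which the following problem is NP-hard. Given a number $K\ge1$ and an instance that uses only these distributions, distinguish between two cases:
\begin{itemize}
\item some IC and IR mechanism has $\Rev\ge K$;
\item every IR mechanism has $\Rev-\Reg\le(1-\eps)K$.
\end{itemize}
In the hard instances, every bidder but one has a non-constant value for at most two items.
\end{theorem}

The reduction goes from formulas to matrices, and then from matrices to markets. Both steps allow a vector $\theta$ of Boolean parameters, which we call {\em signals}. They are needed only in Section \ref{sec:simple}.

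\begin{definition}
An {\em objective} of arity $r$ and size $\mu$ is a function $\Psi_\theta(z)$ of Boolean variables $z$ that is given as a sum of $\mu$ terms. Each term is either a non-constant $\{0,1\}$-valued predicate of at most $r$ variables, or a {\em tag} $z_j(1-\theta_k)$. Each signal occurs in one or two tags.
\end{definition}

\begin{definition}
A {\em $\Delta$-sparse family} of dimension $N$ is given by a symmetric $N\times N$ matrix $M$ of non-negative integers with trace at least $N$, and a multiset of pairs $(j,k)$, also called tags. Its members are
$$M_\theta=M+\sum_{\text{tags }(j,k)}(1-\theta_k)\,e_je_j^\top\enspace.$$
We require that every row of every $M_\theta$ sums to at most $\Delta$, and that every signal occurs in at least one and at most $\Delta$ tags.
\end{definition}

\begin{definition}
A symmetric $N\times N$ matrix $A$ is {\em safe} if $d^\top Ad\ge0$ for all $d\in\{-1,0,1\}^N$. It is {\em $(\beta,\Delta)$-frustrated} if for every $Z\subseteq[N]$ there is an involution $\pi$ of $\{0,1\}^N$ that changes no coordinate in $Z$ and satisfies, for uniform $s$,
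$$\E_s\left[(s-\pi(s))^\top A\,(s-\pi(s))\right]\le-\beta N+\Delta|Z|\enspace.$$
\end{definition}

\begin{lemma}[Matrix Lemma]\label{lem:matrix}
For all $r\ge2$ and $\gamma>0$ there are constants $\beta>0$ and $\Delta$ for which the following holds. Given an objective of arity $r$ and size $\mu$ and an integer $0\le t\le\mu$, one can compute in polynomial time a $\Delta$-sparse family of dimension $N=\Theta(\mu)$, with the same signals, such that for every $\theta$:
\begin{enumerate}
\item if $\min_z\Psi_\theta(z)\ge t$, then $M_\theta$ is safe;
\item if $\min_z\Psi_\theta(z)\le t-\gamma\mu$, then $M_\theta$ is $(\beta,\Delta)$-frustrated.
\end{enumerate}
\end{lemma}

\begin{lemma}[Market Lemma]\label{lem:market}
Let $\beta>0$, and let $\delta\le1/(100\Delta)$ be a power of $1/4$. Given a $\Delta$-sparse family, one can build in polynomial time an instance with $O(N)$ bidders and items, and a polynomial-time computable function $W(\theta)=\Theta(N/\delta^2)$, such that for uniform $\theta$:
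\begin{enumerate}
\item $\opt\ge\E[W(\theta)]-2N\Pr[M_\theta\text{ is not safe}]-O(\delta^2N+N^{2/3})$;
\item every IR mechanism has
$$\Rev-\Reg\le\E[W(\theta)]-\tfrac18\beta\delta N\Pr[M_\theta\text{ is $(\beta,\Delta)$-frustrated}]+O(\delta^2N)\enspace.$$
\end{enumerate}
The hidden constants depend only on $\Delta$, and in particular not on $\delta$. The instance uses seven distributions, or six if there are no signals. They depend only on $\delta$ and are supported on at most three positive rationals each. Every bidder but one has a non-constant value for at most two items.
\end{lemma}

We prove Lemma \ref{lem:matrix} in Section \ref{sec:matrix}, and Lemma \ref{lem:market} in Sections \ref{sec:wire} to \ref{sec:upper}. First we combine them.

\begin{proof}{\em (Theorem \ref{thm:hard2})~}
Take a formula with $\mu$ clauses from Theorem \ref{thm:pcp}. We may delete tautological clauses, and we may repeat all clauses to make $\mu$ larger than any given constant. Let $\Psi$ count the violated clauses, with no signals, and let $t=\lceil\gamma\mu\rceil$. Lemma \ref{lem:matrix} gives a matrix that is safe if the formula is unsatisfiable, and $(\beta,\Delta)$-frustrated if it is satisfiable.

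Apply Lemma \ref{lem:market}, with $N$ so large that $N^{2/3}\le\delta^2N$. In the first case $\opt\ge(1-O(\delta^4))W$. In the second case every IR mechanism has $\Rev-\Reg\le(1-\Omega(\beta\delta^3)+O(\delta^4))W$. The theorem follows with $\eps=\delta^{7/2}$ and $K=(1-\eps)W$, once the constant $\delta$ is small enough in terms of $\beta$ and $\Delta$.
\end{proof}

\begin{corollary}\label{cor:algo}
Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time algorithm outputs a succinct IC and IR mechanism with revenue at least $(1-\eps/2)\opt$. Under the Exponential Time Hypothesis, for every $c>0$, no algorithm approximates $\opt$ within a factor $1-\eps/2$ in time $2^{O((m+n)^{1-c})}$.
\end{corollary}

\begin{proof}
The revenue of a succinct mechanism can be estimated within $\eps K/10$ by sampling, and this separates the two cases of Theorem \ref{thm:hard2}. For the second claim, a formula of size $k$ yields an instance with $m+n\le k\cdot\mathrm{polylog}(k)$. The algorithm would decide it in time $2^{o(k)}$, which contradicts the hypothesis by \cite{IPZ}.
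\end{proof}

\subsection{From Objectives to Matrices}\label{sec:matrix}

\begin{proof}{\em (Lemma \ref{lem:matrix})~}
Hidden constants in this proof depend only on $r$ and $\gamma$.

\paragraph{Step 1: Parity equations.}
Give every occurrence of a variable its own copy. Put an expander on the copies of each variable, and for each edge add the predicate that equals $1$ when its endpoints differ. Suppose $a$ copies of a variable disagree with the majority. Resetting them saves at least $a$ on the new predicates and costs at most $a$ on the old terms. So the minimum is unchanged for every $\theta$, and every variable now occurs in $O(1)$ terms. We keep the name $\Psi_\theta$.

Expand each predicate as $\psi=\sum_S\hat\psi(S)\chi_S$, where $\chi_S(z)=(-1)^{\sum_{j\in S}z_j}$ and $2^r\hat\psi(S)$ is an integer. For each $S\ne\emptyset$, write down $2^r|\hat\psi(S)|$ copies of the equation modulo $2$ that holds exactly when $\hat\psi(S)\chi_S(z)<0$. The number of violated copies is $2^{r-1}(|\hat\psi(S)|+\hat\psi(S)\chi_S(z))$. Summed over $S$, this is $2^{r-1}\psi(z)$ plus a constant. The constant is a non-negative integer, because $\psi$ vanishes somewhere. Repeat every tag $2^{r-1}$ times, and let $\Psi'_\theta(z)$ be the number of violated equations plus the sum of the tags. Then $\Psi'_\theta=2^{r-1}\Psi_\theta+K_0$ for a known integer $0\le K_0=O(\mu)$. Let $t'=2^{r-1}t+K_0$.

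\paragraph{Step 2: Flags.}
Add $F$ new bits called {\em flags}, where $F$ is $t'+\mu+1$ plus the number of equations. Assign a different flag to each equation, and {\em mark} any $t'$ flags. Variables and flags together are the {\em primary} bits. We define sets of primary bits, called {\em checks}:
\begin{itemize}
\item for each equation, the set of its variables, together with its flag if its right-hand side is $1$;
\item for each edge of an expander on the flags, the set of its two endpoints.
\end{itemize}
There are $\Theta(\mu)$ primary bits and $\Theta(\mu)$ checks. For some constant $h$, each check has at most $h$ bits and each bit is in at most $h$ checks. For a set $P$ of primary bits, define
$$\Phi_\theta(P)=\#\{\text{checks }S:|S\cap P|\text{ is odd}\}+\sum_{\text{tags }(j,k):\,j\in P}(1-\theta_k)-\#\{\text{marked flags in }P\}\enspace.$$

Suppose $\min\Psi_\theta\ge t$. We claim that $\Phi_\theta(P)\ge0$ for all $P$. Let $Y$ be the set of flags in $P$, and let $z$ be the indicator vector of the variables in $P$. If $|Y|\le F/2$, then at least $|Y|$ expander checks are odd, and they pay for the marked flags. Otherwise at least $F-|Y|$ expander checks are odd. The check of every violated equation whose flag is in $Y$ is odd too, and at most $F-|Y|$ equations have a flag outside $Y$. Hence $\Phi_\theta(P)\ge\Psi'_\theta(z)-t'\ge0$.

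Suppose instead that $\Psi_\theta(z)\le t-\gamma\mu$ for some $z$. Let $P^*$ consist of all flags and the variables with $z_j=1$. Then $\Phi_\theta(P^*)=\Psi'_\theta(z)-t'\le-\gamma\mu$. Removing one bit from a set raises $\Phi_\theta$ by at most $h+1$, so
\begin{equation}\label{eq:robust}
\Phi_\theta(P)\le-\gamma\mu+(h+1)\,|P^*\setminus P|\qquad\text{for all }P\subseteq P^*\enspace.
\end{equation}

\paragraph{Step 3: Counters.}
Give each check $S$ its own $B$ further bits, where $B$ is a large constant. We read them as a binary number $C_S\in\{0,\dots,2^B-1\}$, the {\em counter} of $S$. Let $N$ be the total number of primary and counter bits. Define the linear forms $\lambda_S(s)=\sum_{j\in S}s_j+2C_S(s)$, and define the symmetric matrix $M$ by
$$d^\top Md=\sum_{\text{checks }S}\lambda_S(d)^2-\sum_{\text{marked flags }j}d_j^2\enspace.$$
The entries of $M$ are non-negative integers, since every flag lies in a check. For large $B$ most bits are counter bits, and these have diagonal entries at least $4$, so the trace is at least $N$. With the tags of Step 1 we obtain a $\Delta$-sparse family for a constant $\Delta$, which we take to be at least $h(h+1)$.

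Let $d\in\{-1,0,1\}^N$, and let $P$ be the set of primary bits where $d$ is nonzero. If $|S\cap P|$ is odd, then $\lambda_S(d)$ is odd and $\lambda_S(d)^2\ge1$. So $d^\top M_\theta d\ge\Phi_\theta(P)$, which proves part 1.

\paragraph{Step 4: The involution.}
For part 2, fix $Z\subseteq[N]$. The {\em level} of a check $S$ at $s\in\{0,1\}^N$ is
$$\left\lfloor\lambda_S(s)/2\right\rfloor=C_S(s)+\Big\lfloor\tfrac12\sum_{j\in S}s_j\Big\rfloor\enspace.$$
Call $S$ {\em stuck} if one of its counter bits is in $Z$ or its level is outside $\{h,\dots,2^B-1\}$. If $S$ is not stuck, then for every setting of the primary bits exactly one value of the counter gives the same level. Call a primary bit {\em frozen} if it is in $Z$ or in a stuck check. Let $P(s)$ be the set of unfrozen bits of $P^*$.

Define $\pi(s)$ by flipping the bits in $P(s)$ and then resetting the counter of every check that is not stuck so as to restore its level. No bit of a stuck check or of its counter changes. So $\pi$ preserves all levels and changes no coordinate in $Z$. The set $P(s)$ depends on $s$ only through the levels, so $P(\pi(s))=P(s)$. Applying $\pi$ twice therefore restores the primary bits. It also restores the counters, since these are determined by the primary bits and the levels. Thus $\pi$ is an involution.

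Let $d=s-\pi(s)$. As the levels agree, $\lambda_S(d)^2$ is $1$ if $|S\cap P(s)|$ is odd and $0$ otherwise. Hence $d^\top M_\theta d=\Phi_\theta(P(s))$. Given the primary bits, only $h$ values of a counter put its level out of range. So the expected number of frozen bits is at most $h|Z|+h^22^{-B}\cdot\#\{\text{checks}\}$. By \eqref{eq:robust}, for a large enough constant $B$,
$$\E_s[d^\top M_\theta d]\le-\gamma\mu/2+h(h+1)|Z|\enspace.$$
Since $N=\Theta(\mu)$, part 2 follows.
\end{proof}

\subsection{Nearly Optimal Mechanisms for a Single Wire}\label{sec:wire}

Let $\kappa\in\{7/2,9/2\}$, and set
$$H=4/\delta^2\enspace,\qquad L=(1-\delta)H\enspace,\qquad T=(L+\kappa)/\delta^4\enspace.$$
A {\em wire} is a bidder with independent values $v$ for an {\em output} item and $v'$ for an {\em input} item.
\begin{itemize}
\item With probability $\delta^4$ we have $v=T$, and we call the type {\em top}. Otherwise the type is {\em ordinary}, and $v$ equals $L$ or $H$ with conditional probabilities $\delta$ and $1-\delta$.
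\item The value $v'$ equals $\frac12$, $4$ or $8$ with probabilities $1-4\delta$, $2\delta$ and $2\delta$.
\end{itemize}
The type $(H,\frac12)$ is {\em typical}. It has probability $1-O(\delta)$.

Suppose the output costs the seller $c=1+\sigma$ and the input costs her $c'=1+\sigma'$, where $\sigma,\sigma'\in\{0,1\}$. A mechanism for the wire assigns to each type a fraction $a$ of the output, a fraction $b$ of the input, and a payment $p$. Its {\em profit} is $\Pi=\E[p-ca-c'b]$. Define
$$\Gamma=5-\kappa-\sigma-2\sigma'\enspace,\qquad q^*=\begin{cases}\delta&\text{if }\Gamma>0,\\0&\text{otherwise,}\end{cases}\qquad\Pi^*=L+\kappa+\delta\left(14-2\sigma'+\max\{\Gamma,0\}\right)\enspace.$$
Note that $|\Gamma|\ge\frac12$. A wire with $\kappa=7/2$ is a {\em copy wire}, and it has $q^*=\delta(1-\sigma')$. A wire with $\kappa=9/2$ is a {\em gate wire}, and it has $q^*=\delta(1-\sigma)(1-\sigma')$.

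For $q\in\{0,\delta\}$, let $\calM_q$ be the menu with the following options $(a,b)$:
$$(q,0)\text{ at price }qH\enspace,\qquad(q,1)\text{ at price }qL+8\enspace,\qquad(1,0)\text{ at price }(1-q)T-9\enspace.$$
Using $\delta L+8=\delta H+4$, one checks that the choices in the table maximize utility. We always break ties in this way.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|ccccc}
type&$(H,\frac12)$&$(H,4)$&$(H,8)$, $(L,8)$&$(L,\frac12)$, $(L,4)$&top\\\hline
$\calM_\delta$&$(\delta,0)$&$(\delta,1)$&$(\delta,1)$&$(0,0)$&$(1,0)$\\
$\calM_0$&$(0,0)$&$(0,0)$&$(0,1)$&$(0,0)$&$(1,0)$
\end{tabular}
\end{center}
The {\em fallback menu} offers only $(1,0)$ at price $T-9$, which exactly the top types buy.

\begin{lemma}\label{lem:wirelow}
The menu $\calM_{q^*}$ has profit at least $\Pi^*-O(\delta^2)$. The fallback menu has profit at least $\Pi^*-O(\delta)$.
\end{lemma}

\begin{proof}
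The top types contribute $(1-q)(L+\kappa)-O(\delta^4)$ under $\calM_q$, and $L+\kappa-O(\delta^4)$ under the fallback menu. This proves the second claim. Under $\calM_0$ the ordinary types contribute $2\delta(8-c')-O(\delta^2)$, so the profit is $L+\kappa+\delta(14-2\sigma')-O(\delta^2)$.

Under $\calM_\delta$ the expected payment of an ordinary type is
$$(1-\delta)(\delta H+16\delta)+2\delta^2(\delta H+4)=\delta L+24\delta-O(\delta^2)\enspace,$$
and its expected cost is at most $\delta c+4\delta c'$. So the profit is at least $L+\kappa+\delta(19-\kappa-\sigma-4\sigma')-O(\delta^2)$. Finally, $19-\kappa-\sigma-4\sigma'=14-2\sigma'+\Gamma$.
\end{proof}

The next lemma says that $\Pi^*$ is essentially the best profit, and that to come close to it the seller must give the typical type approximately $(q^*,0)$.

\begin{lemma}\label{lem:wireup}
Consider any IR mechanism for a wire. Let $r$ be its regret, and let $(a^\circ,b^\circ)$ be the allocation of the typical type. Then
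$$\Pi-\E[r]\le\Pi^*-\tfrac14\left(|a^\circ-q^*|+b^\circ\right)+O(\delta^2)\enspace.$$
\end{lemma}

\begin{proof}
Let $\bar u\ge0$ be the utility of a type from its best report. Then
$$\Pi-\E[r]=\E\left[(v-c)a+(v'-c')b-\bar u\right]\enspace.$$
Let $q$ be the largest value of $a$ over the ordinary types. An ordinary type pays at most $H+8$, so every top type has $\bar u\ge Tq-H-8$. The top types therefore contribute at most
$$\delta^4\left((1-q)T+H+16\right)=(1-q)(L+\kappa)+O(\delta^2)\enspace.$$

Now condition on the type being ordinary. A type can imitate a lower type, whose utility is non-negative. Hence
$$\bar u(H,v')\ge\delta H\,a(L,v')\qquad\text{and}\qquad\bar u(v,8)\ge4\,b(v,4)\enspace.$$
We drop the terms $-\bar u(L,\frac12)$ and $-\bar u(L,4)$ from the conditional expectation and group the others as follows.
\begin{enumerate}
\item For $v'\in\{\frac12,4\}$, the terms in $a(L,v')$ and $\bar u(H,v')$ sum to at most $0$, because $\delta L=(1-\delta)\delta H$.
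\item The terms in $b(L,4)$ and $\bar u(L,8)$ sum to at most $0$, because these two types are equally likely.
\item Let $X=\delta H\,a(L,8)\le4q/\delta$, let $Y=4\,b(H,4)\le4$, and let $\rho=(3-\sigma')/4\le1$. The terms in $a(L,8)$, $b(H,4)$ and $\bar u(H,8)$ sum to at most
$$2\delta(1-\delta)\left(X+\rho Y-\max\{X,Y\}\right)\le2\delta\rho\min\{X,Y\}\le(6-2\sigma')\min\{q,\delta\}\enspace.$$
\item The terms in $a(H,\cdot)$ sum to at most $(1-\delta)(H-c)q-(q-a^\circ)$, because the coefficient of $a^\circ$ is at least $1$.
\item The terms in $b(\cdot,8)$ sum to at most $\delta(14-2\sigma')$, and those in $b(\cdot,\frac12)$ to at most $-b^\circ/4$.
\end{enumerate}
The sum of these bounds has absolute value $O(\delta^{-2})$, so multiplying it by $1-\delta^4$ changes it by $O(\delta^2)$. When we add the top types, the terms $(1-\delta)Hq$ and $-Lq$ cancel. We get
$$\Pi-\E[r]\le L+\kappa+\delta(14-2\sigma')+J(q)-(q-a^\circ)-b^\circ/4+O(\delta^2)\enspace,$$
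where $J(q)=(6-2\sigma')\min\{q,\delta\}-(\kappa+(1-\delta)c)\,q$.

On $[0,\delta]$ the slope of $J$ is $\Gamma+\delta c$, which has the sign of $\Gamma$ and absolute value at least $\frac14$. Beyond $\delta$ the slope is below $-\kappa$. So $J(q)\le J(q^*)-\frac14|q-q^*|$, and $J(q^*)\le\delta\max\{\Gamma,0\}+2\delta^2$. The lemma follows from $|a^\circ-q^*|\le(q-a^\circ)+|q-q^*|$.
\end{proof}

\subsection{From Matrices to Markets}\label{sec:market}

We now define the instance of Lemma \ref{lem:market}. Every item $j$ has an {\em owner}, a bit $\sigma_j$, and a {\em cost} $c_j=1+\sigma_j$. Costs are only an accounting device, and owners are ordinary bidders with no special rights.
\begin{itemize}
\item There are $N$ {\em main} items, all owned by one bidder, the {\em hub}. Her value for item $j$ is $1+s_j$, where $s$ is uniform in $\{0,1\}^N$. Here $\sigma_j=s_j$.
\item For each signal $k$ there is a {\em signal} item, owned by a separate bidder with value $(3+\theta_k)/2$, where $\theta_k$ is a fair coin. Its bit is $\theta_k$.
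\item There are {\em dummy} items, each owned by a separate bidder with the constant value $1$. Their bits are $0$.
\end{itemize}
For every main item $j$ we add the following wires with output $j$:
\begin{itemize}
\item $M_{jk}$ copy wires with input $k$, for each main item $k\ne j$;
\item $M_{jj}$ gate wires, each with its own dummy item as input;
\item one gate wire for each tag $(j,k)$, with the item of signal $k$ as input.
\end{itemize}
A bidder is {\em interested} in an item if she owns it or is a wire that has it as input or output. All other values are the constant $\frac12$.

There are between $N$ and $\Delta N$ wires. Each item is the output of at most $\Delta$ wires and the input of at most $\Delta$ wires. The distributions used are the two constants, the hub's distribution, the input distribution, the two output distributions, and the distribution of the signal owners.

Let $y$ denote the types of all wires. Let $q_g$ and $\Pi^*_g$ be the quantities $q^*$ and $\Pi^*$ of wire $g$ at the costs of its two items. They are functions of $s$ and $\theta$. By construction, the share of main item $j$ left over when each wire $g$ takes $q_g$ of its output is
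\begin{equation}\label{eq:target}
1-\sum_{g\text{ with output }j}q_g=f_j(s)\enspace,\qquad\text{where }f(s)=\one-\delta M_\theta(\one-s)\in[0,1]^N\enspace.
\end{equation}
The benchmark is
$$W(\theta)=\E_s\Big[\sum_{\text{items }j}c_j+\sum_{\text{wires }g}\Pi^*_g\Big]\enspace.$$
It is computable in polynomial time, and it is $\Theta(N/\delta^2)$ because $\Pi^*_g=\Theta(\delta^{-2})$.

\subsection{Nearly Optimal Mechanism When the Matrix Is Safe}\label{sec:lower}

We first show how to charge the hub.

\begin{lemma}\label{lem:fee}
Let $A$ be safe, and suppose $x(s)=x(0)+As\in[0,1]^N$ for all $s\in\{0,1\}^N$. Then there is an IC and IR mechanism for the hub alone that gives type $s$ either $x(s)$ or nothing, has non-negative payments, and has revenue at least $\E[(\one+s)\cdot x(s)]-O(N^{2/3})$.
\end{lemma}

\begin{proof}
Let $U(s)=x(0)\cdot s+\frac12s^\top As$. Safety gives $0\le U(s)\le s\cdot x(s)$. For any $s$ and $s'$, with $d=s'-s$,
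$$U(s')-U(s)-x(s)\cdot d=\tfrac12d^\top Ad\ge0\enspace.$$
Let $\phi=\max\{0,\E[U]-N^{2/3}\}$, and offer each $x(s)$ at the price $(\one+s)\cdot x(s)-U(s)+\phi\ge0$. Type $s'$ gets utility $U(s)+x(s)\cdot d-\phi\le U(s')-\phi$ from this option. So she takes her own option if $U(s')\ge\phi$, and nothing otherwise.

Since $U(s')-U(s)=\frac12(x(s)+x(s'))\cdot d$, flipping one bit changes $U$ by at most $1$. By the Efron--Stein inequality the variance of $U$ is at most $N$. So the hub declines with probability at most $N^{-1/3}$, which loses welfare at most $2N^{2/3}$. Her expected utility is at most $N^{2/3}+N^{1/2}$.
\end{proof}

\begin{proof}{\em (Lemma \ref{lem:market}, part 1)~}
We serve the wires first and give what remains to the owners.

\paragraph{The wires.}
A wire {\em claims} its output if its type is top, and claims its input if $v'\in\{4,8\}$. Wire $g$ is offered:
\begin{enumerate}
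\item nothing, if another wire with the same output has a top type;
\item otherwise the fallback menu, if another wire claims the input or the output of $g$;
\item otherwise the menu $\calM_{q_g}$.
\end{enumerate}
In the first two cases we call $g$ {\em restricted}. The menu does not depend on the bid of $g$, so the mechanism is IC and IR for the wires. Which case applies depends only on the types of the other wires. The first case has probability $O(\delta^4)$ and loses $\Pi^*_g=O(\delta^{-2})$. The second has probability $O(\delta)$ and loses $O(\delta)$. By Lemma \ref{lem:wirelow}, the expected profit from $g$ is at least $\E[\Pi^*_g]-O(\delta^2)$.

Consider an unclaimed item. No wire takes it as an input, and each wire $g$ with this output takes at most $q_g$ of it.

Now consider a claimed item $j$. Interested wires that do not claim $j$ are restricted and take none of it. If some wire claims $j$ as its output, then no other wire takes any of $j$, and that wire takes all or none of it, depending only on $y$. Otherwise only a wire with input $j$ can take it, and only if it is the sole claimant. By the table, what this wire takes is non-decreasing in $q_g$. In turn $q_g$ is non-increasing in $\sigma_j$, and it depends only on $\sigma_j$ if $j$ is a main item. So the wires take a total of $0$ or $1$ of a claimed item $j$, and this total is non-increasing in $\sigma_j$. For a main item it depends only on $y$ and $s_j$.

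\paragraph{Owners other than the hub.}
Such an owner receives what the wires leave of her item. A dummy owner pays her value. For a signal owner, fix the other bids, and let $x^0\le x^1$ be her allocations at $\theta_k=0$ and $\theta_k=1$. She pays $\frac32x^0$ and $2x^1-\frac12x^0$ respectively. This is IC and IR. Her expected payment is $\frac12(x^0+2x^1)$, which is the expected cost of what she receives.

\paragraph{The hub.}
Fix $y$ and $\theta$. Let $Z$ be the set of claimed main items, and let $s^Z$ be $s$ with the coordinates in $Z$ set to $0$. Define
\begin{equation}\label{eq:hub}
x_j(s)=\begin{cases}\text{what the wires leave of item }j&\text{if }j\in Z,\\f_j(s^Z)&\text{if }j\notin Z.\end{cases}
\end{equation}
This is feasible by \eqref{eq:target}, because $M_\theta$ is non-negative and so $f(s^Z)\le f(s)$. Moreover $x(s)=x(0)+As$ for a block diagonal matrix $A$. Its block on $Z$ is diagonal with entries in $\{0,1\}$, and its other block is a principal submatrix of $\delta M_\theta$. If $M_\theta$ is safe, then so is $A$, and we offer the hub the menu of Lemma \ref{lem:fee}. Otherwise we offer her nothing. Her menu depends only on $y$ and $\theta$, so the mechanism is IC and IR for her too.

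\paragraph{Revenue.}
Under \eqref{eq:hub}, only unclaimed main items can be partly unsold. The unsold part of such an item $j$ is at most $\Delta\delta$. It is zero if all wires with output $j$ are typical and unrestricted: then none of their inputs is claimed, so $f_j(s^Z)=f_j(s)$, and each of them takes exactly $q_g$. This condition fails with probability $O(\delta)$. So the expected total cost of the unsold parts is $O(\delta^2N)$.

Each wire pays its profit plus the cost of what it receives. In expectation the other owners pay the cost of what they receive. The hub pays the cost of $x(s)$, up to an expected loss of $O(N^{2/3})$ if $M_\theta$ is safe and at most $2N$ if it is not. Adding these payments proves part 1.
\end{proof}

\subsection{Loss of Revenue When the Matrix Is Frustrated}\label{sec:upper}

Fix any IR mechanism. The {\em net payment} $\tilde p_i$ of bidder $i$ is her payment minus $\frac12$ times the total amount she receives of items in which she is not interested. Her utility from any report is her value for the items of interest minus her net payment. Let $\omega_j$ be the share of item $j$ that does not go to an interested bidder, and let $x_j$ be the share that goes to its owner. Define the {\em score} of an outcome as
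\begin{equation}\label{eq:score}
R=\tilde p_{\mathrm{hub}}+\sum_{\text{wires }g}\tilde p_g+\sum_{j\text{ not main}}c_jx_j+\frac12\sum_{\text{items }j}\omega_j\enspace.
\end{equation}

\begin{lemma}\label{lem:score}
Let $\Reg_0$ be the total expected regret of the signal owners. Let $\Reg(\theta)$ be the total expected regret of the hub and the wires, conditioned on $\theta$. Then $\Rev\le\E[R]+\Reg_0$, and for every $\theta$,
$$\E[R\mid\theta]\le W(\theta)+\Reg(\theta)+O(\delta^2N)\enspace.$$
If $M_\theta$ is $(\beta,\Delta)$-frustrated, the last bound holds with $\beta\delta N/8$ subtracted from its right-hand side.
\end{lemma}

\begin{proof}
The net payment of a dummy owner is at most $x_j$. For a signal owner, fix the other bids, and let $x^0$ and $x^1$ be her two allocations. Her low type has net payment at most $\frac32x^0$. Her high type can imitate the low type, so its net payment is at most $2x^1-\frac12x^0$ plus its regret. Hence her expected net payment is at most $\E[c_jx_j]$ plus her expected regret. The total payment exceeds the total net payment by at most $\frac12\sum_j\omega_j$. This proves the first claim.

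From now on fix $\theta$. Let $a_g$ and $b_g$ be the shares of its output and input that wire $g$ receives. By IR, $\tilde p_{\mathrm{hub}}\le\sum_{j\text{ main}}c_jx_j$. For every item, $x_j$ equals $1-\omega_j$ minus the shares of the interested wires. Substituting this in \eqref{eq:score} and using $c_j\ge1$ gives
$$R\le\sum_jc_j-\frac12\sum_j\omega_j+\sum_g\left(\tilde p_g-c_{\mathrm{out}(g)}a_g-c_{\mathrm{in}(g)}b_g\right)\enspace.$$
Once all other bids are fixed, wire $g$ faces an IR mechanism with fixed costs. So Lemma \ref{lem:wireup} yields
\begin{equation}\label{eq:loss}
\E[R\mid\theta]\le W(\theta)-\tfrac14\E[\Lambda\mid\theta]+\sum_g\E[r_g\mid\theta]+O(\delta^2N)\enspace,
\end{equation}
where
$$\Lambda=\Lambda(s,y)=\sum_j\omega_j+\sum_{g\text{ typical}}\left(|a_g-q_g|+b_g\right)\ge0\enspace.$$
This proves the second claim.

Now suppose $M_\theta$ is frustrated, and fix $y$. Let $Z$ be the set of main items that are the input or output of a wire whose type is not typical. Write $x(s)$ for the hub's allocation of the main items. By \eqref{eq:target},
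\begin{equation}\label{eq:close}
\sum_{j\in[N]\setminus Z}|x_j(s)-f_j(s)|\le\Lambda(s,y)\enspace.
\end{equation}
Let $\pi$ be the involution for this $Z$, and write $s'=\pi(s)$ and $d=s-s'$. The hub can report $s'$ when her type is $s$, and $s$ when her type is $s'$. Adding the two resulting inequalities gives
$$(x(s)-x(s'))\cdot d\ge-r_{\mathrm{hub}}(s)-r_{\mathrm{hub}}(s')\enspace.$$
On the other hand, $f(s)-f(s')=\delta M_\theta d$, and $d\in\{-1,0,1\}^N$ vanishes on $Z$. So \eqref{eq:close} gives
$$(x(s)-x(s'))\cdot d\le\delta\,d^\top M_\theta d+\Lambda(s,y)+\Lambda(s',y)\enspace.$$
Both $s$ and $s'$ are uniform. Averaging over $s$ and then over $y$, we obtain
$$2\E[\Lambda\mid\theta]\ge\delta\left(\beta N-\Delta\E|Z|\right)-2\E[r_{\mathrm{hub}}\mid\theta]\enspace.$$
Since $\E|Z|=O(\delta N)$, substituting this in \eqref{eq:loss} proves the last claim.
\end{proof}

Averaging Lemma \ref{lem:score} over $\theta$ proves part 2 of Lemma \ref{lem:market}.

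\section{Impossibility of Simple and Nearly Optimal Mechanisms}\label{sec:simple}

The mechanism of Section \ref{sec:lower} has to decide whether $M_\theta$ is safe. We now show that on suitable instances no nearly optimal mechanism avoids a hard computation.

\begin{theorem}[Thm.~\ref{thm:simple} elaborated]\label{thm:simple2}
Suppose a local generator exists. Then there are a constant $\eps>0$ and instances $I_\ell$, with $O(\ell)$ bidders and items and with values drawn from seven fixed distributions, such that:
\begin{itemize}
\item every succinct family of $\eps$-IC and IR mechanisms has $\Rev<(1-\eps)\opt$ on $I_\ell$ for all large $\ell$;
\item some succinct family of BIC and IR mechanisms has $\Rev\ge(1-\eps)\opt$ on $I_\ell$ for all large $\ell$.
\end{itemize}
\end{theorem}

The second part rests on the following lemma, which makes no assumption on $M_\theta$.

\begin{lemma}\label{lem:bic}
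The instances of Section \ref{sec:market} have succinct BIC and IR mechanisms with revenue at least $\E[W(\theta)]-O(\delta^2N+N^{2/3})$.
\end{lemma}

\begin{proof}
Treat all bidders except the hub as in Section \ref{sec:lower}, and define $x(s)=x(0)+As$ by \eqref{eq:hub} for all $y$ and $\theta$. Let $\bar x(s)=\bar x(0)+\bar As$ be its average over $y$ and $\theta$. Each entry of $\bar x(0)$ and $\bar A$ is an average over $O(1)$ types, so it can be computed exactly.

The matrix $\bar A$ is symmetric and non-negative, and $\bar A_{jk}\le\delta M_{jk}$ for $j\ne k$. By the table in Section \ref{sec:wire}, $A_{jj}=1$ whenever some wire with input $j$ has type $(H,4)$ and is unrestricted. There are $\sum_{k\ne j}M_{jk}$ wires with input $j$. The corresponding events are disjoint, and each has probability at least $2\delta(1-\delta)(1-\delta^4)(1-10\Delta\delta)\ge\delta$. So $\bar A$ is diagonally dominant, hence positive semidefinite, hence safe.

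Apply Lemma \ref{lem:fee} to $\bar x$. If the reported type $s$ declines in that mechanism, the hub gets and pays nothing. Otherwise its price there is $\alpha(s)\,(\one+s)\cdot\bar x(s)$ for some $\alpha(s)\in[0,1]$. We give her $x(s)$ and charge her $\alpha(s)\,(\one+s)\cdot x(s)$. This is IR. It is BIC because every report has the same expected allocation and payment as in Lemma \ref{lem:fee}. The revenue is counted as in Section \ref{sec:lower}, now with no loss from unsafe matrices. All steps take polynomial time, and all allocation probabilities are dyadic.
\end{proof}

\begin{proof}{\em (Theorem \ref{thm:simple2})~}
Let $G$ be a local generator. For $z\in\{0,1\}^\ell$ and $w,\theta\in\{0,1\}^{2\ell}$, define
$$\Psi_\theta(z,w)=\sum_{k=1}^{2\ell}\Big(|w_k-G_k(z)|+(1-w_k)+2w_k(1-\theta_k)\Big)\enspace.$$
This is an objective of constant arity and size $\mu=8\ell$. We have $(1-w_k)+2w_k(1-\theta_k)=|w_k-\theta_k|+(1-\theta_k)$. So $\min\Psi_\theta$ is the Hamming distance from $\theta$ to the image of $G$, plus the number of zeros in $\theta$. Apply Lemma \ref{lem:matrix} with $t=\lfloor1.15\ell\rfloor$ and $\gamma=0.01$. Let $I_\ell$ be the instance of Lemma \ref{lem:market} for a small constant $\delta$, and let $\eps=\delta^{7/2}$.

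At most $2^\ell\cdot2^{0.94\ell}$ strings are within distance $0.2\ell$ of the image of $G$, since the binary entropy of $0.1$ is below $0.47$. A uniform $\theta$ has between $0.95\ell$ and $1.05\ell$ zeros with probability $1-o(1)$. So for uniform $\theta$ the matrix $M_\theta$ is safe with probability $1-o(1)$. By both parts of Lemma \ref{lem:market}, for large $\ell$,
\begin{equation}\label{eq:optW}
\left|\opt-\E[W(\theta)]\right|=O(\delta^2N)\enspace.
\end{equation}
Lemma \ref{lem:bic} now gives a BIC mechanism with revenue $(1-O(\delta^4))\opt$, which proves the second part.

Next let $\theta=G(z)$ for uniform $z$. Then $\theta$ has at most $1.05\ell$ zeros with probability $1-o(1)$, since otherwise counting zeros would break $G$. For large $\ell$ we have $1.05\ell\le t-\gamma\mu$. So $M_\theta$ is $(\beta,\Delta)$-frustrated with probability $1-o(1)$.

Suppose that for infinitely many $\ell$ a succinct $\eps$-IC and IR mechanism earns at least $(1-\eps)\opt$. Let $D(\theta)=W(\theta)-\E[R\mid\theta]$, where $R$ is its score. The total regret at any profile is $O(\eps N)$, and $\eps\cdot\opt=O(\delta^{3/2}N)$. So \eqref{eq:optW} and the first claim of Lemma \ref{lem:score} give
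$$\E_{\theta\text{ uniform}}[D(\theta)]\le O(\delta^{3/2}N)\enspace,$$
while the other two claims give
$$\E_{z}[D(G(z))]\ge(1-o(1))\,\beta\delta N/8-O(\delta^2N)\enspace.$$
If $\delta$ is small enough in terms of $\beta$ and $\Delta$, these differ by at least $\beta\delta N/16$ for large $\ell$.

This yields a distinguisher. Given $\theta$, it samples $s$ and $y$, runs the mechanism once, and computes $X=W(\theta)-R$ from the realized outcome. The score is linear in the outcome, so $\E[X\mid\theta]=D(\theta)$. Also $|X|\le Q$ for some $Q=\mathrm{poly}(\ell)$. The distinguisher accepts with probability $\frac12+\frac X{2Q}$, up to an exponentially small rounding error. It has polynomial size and advantage $\Omega(\beta\delta N/Q)$ for infinitely many $\ell$, contradicting Definition \ref{def:prg}.
\end{proof}

\end{document}
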